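# Constraint satisfaction in Presburger arithmetic: a dichotomy with addition, and all of NP without it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the dichotomy question for constraint satisfaction problems (CSPs) definable in Presburger arithmetic. Every problem in NP is polynomial-time Turing equivalent to the CSP of five relations defined by Boolean combinations of linear equations. This holds over $\mathbb Z$, $\mathbb Q$ and $\mathbb R$. Hence, unless P = NP, neither Presburger CSPs nor semilinear CSPs have a dichotomy, and their tractability is undecidable. In contrast, every Presburger CSP whose language contains the relation $x+y=z$ is in P or NP-complete, and the classification is effective.

## 1. Introduction

A *template* $\mathbb A$ is a structure with finitely many relations. The problem $\mathrm{CSP}(\mathbb A)$ asks whether a given conjunction of atomic formulas is satisfiable in $\mathbb A$. Equality constraints can be removed by identifying variables. A relation is *pp-definable* if it is defined by an existentially quantified conjunction of atomic formulas. Adding such a relation to $\mathbb A$ does not change the complexity of the CSP.

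A *Presburger template* has domain $\mathbb Z$ and relations that are first-order definable in $(\mathbb Z;<,+,1)$. *Semilinear templates* are defined in the same way over $\mathbb Q$ or $\mathbb R$. All their CSPs are in NP, by quantifier elimination and because integer and linear programming are in NP. A template *contains addition* if $x+y=z$ is one of its relations.

Jonsson and Lööw [13] proposed the systematic study of Presburger CSPs. Bodirsky, Martin, Mamino and Mottet [7] call a complete classification "a very ambitious goal". The same programme has been pursued for semilinear templates [4, 6, 14].

### Previous results

A P versus NP-complete dichotomy is known for the following classes.

- Finite templates (Bulatov [10], Zhuk [21]).
- Templates definable in $(\mathbb Z;<)$ (Bodirsky, Martin and Mottet [8], with a corrected proof by Pieper [18]).
- Semilinear templates that contain addition (Jonsson and Thapper [14], extending Bodirsky, Jonsson and von Oertzen [4, 5]).
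- Templates that contain addition and are definable in $(\mathbb Z;+,1)$, that is, without the order [7].

For integer templates with both addition and order, partial results appear in [13, 14].

On the negative side, every decision problem is polynomial-time Turing equivalent to some infinite-domain CSP (Bodirsky and Grohe [3]). Non-dichotomy results are also known for templates definable with multiplication, in $(\mathbb Z;+,\times)$ (see [1]), and for stable $\omega$-categorical templates, where the examples lie outside NP [2]. To my knowledge, none was known for Presburger or semilinear templates.

### New results

For a language $L$, let $\mathrm{AND}(L)$ be the set of finite lists of words that all belong to $L$. It is polynomial-time Turing equivalent to $L$.

**Theorem A.** *For every $L\in\mathrm{NP}$ there are five Boolean combinations of linear equations with integer coefficients, each in at most twelve variables, with the following property. If $\mathbb A_L$ is the template they define over $\mathbb Z$, $\mathbb Q$ or $\mathbb R$, then $\mathrm{CSP}(\mathbb A_L)$ and $\mathrm{AND}(L)$ are polynomial-time many-one equivalent. The formulas can be computed from a nondeterministic machine for $L$ and a polynomial bound on its running time.*

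**Corollary.** *Fix $G\in\{\mathbb Z,\mathbb Q,\mathbb R\}$ and consider the templates definable in $(G;+,1)$.*

1. *Every CSP in NP, whatever its template, is polynomial-time many-one equivalent to the CSP of one of them.*
2. *If $\mathrm P\ne\mathrm{NP}$, one of them has a CSP that is neither in P nor NP-complete.*
3. *If $\mathrm P\ne\mathrm{NP}$, no algorithm decides from the defining formulas whether the CSP is in P, even under the promise that it is in P or NP-complete.*

The second theorem removes the restriction to order-free definitions from [7]. Its criterion uses the rings
$$\mathbb Z_{(d)}=\{a/b: a,b\in\mathbb Z,\ b\ge1,\ \gcd(b,d)=1\},\qquad d\ge 1.$$
Fix $d$, and let $G=\mathbb Z$ (the *discrete case*) or $G=\mathbb Z_{(d)}$ (the *dense case*). In both cases $G$ is a principal ideal domain and $G/dG=\mathbb Z/d\mathbb Z$. In the dense case, every residue class modulo $d$ is dense in $\mathbb R$.

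An *atom* is an equation $g=0$, a congruence $g\equiv0\pmod d$, or, **in the dense case only**, an inequality $g\ge0$. Here $g$ is an affine function with integer coefficients. A relation on $G$ is *Horn* if it is defined by a conjunction of clauses
$$(g_1=0\wedge\dots\wedge g_n=0)\ \to\ \text{atom},\qquad n\ge0 .$$

**Theorem B.** *If $\mathbb A$ is a Presburger template that contains addition, then $\mathrm{CSP}(\mathbb A)$ is in P or NP-complete.*

*More precisely, if every nonempty relation contains the zero tuple, the problem is trivial. Otherwise $\mathbb A$ has a normal form $\mathbb A^*$ over $\mathbb Z$ or some $\mathbb Z_{(d)}$, constructed in Section 3.1. If all relations of $\mathbb A^*$ are Horn, then $\mathrm{CSP}(\mathbb A)$ is in P. If not, it is NP-complete.*

*There is an algorithm that, given the formulas defining $\mathbb A$, outputs a true one of the two statements "in P" and "NP-complete".*

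Sections 2 and 3 are independent of each other.

## 2. Linear equations capture all of NP

As in [3], a path in the instance spells an input word. Tuples of numbers along the path describe the configurations of a verifier.

The difficulty is to show that *arbitrary* instances are no harder than $L$. An instance can identify single coordinates of different tuples, or assemble a tuple from unrelated computations. It might thereby ask hard questions about the witnesses for $L$. Lemma 2 gives a linear code in which one checksum equation rules out all such mixing.

### 2.1 Certificates of predictable length

Let $L\subseteq\Sigma^*$ with $|\Sigma|=2$. A *transducer* has a finite alphabet $\Delta\supseteq\Sigma$, a finite state set $Q$ with distinct states $q_0,q_f$, and finitely many transitions $(q,a,w,q')\in Q\times\Delta\times\Delta^*\times Q$. Such a transition goes from $q$ to $q'$, reads the letter $a$ and writes the word $w$.

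A *run* is a sequence of consecutive transitions starting at $q_0$. A finite run that reads $v$ and writes $u$ is a *certificate* for $x\in\Sigma^*$ if it ends in $q_f$ and $v=xu$.

The next lemma is the usual encoding of computations in Post's correspondence problem (compare [9]), with a clock added.

**Lemma 1.** *For $L\in\mathrm{NP}$ there are a transducer and a function $\tau:\Sigma^*\to\mathbb N$, computable in unary in polynomial time, such that:*

- *(a) $x\in L$ if and only if $x$ has a certificate;*
- *(b) every certificate for $x$ has exactly $\tau(x)$ transitions;*
- *(c) no transition enters $q_0$, and every state has an outgoing transition.*

*Proof.* We use machines with one tape, infinite to the right. Let $N$ be a nondeterministic machine deciding $L$ in polynomial time $p(|x|)$, and let it idle after halting. Let $C$ be a deterministic machine whose running time $t(x)$ is polynomially bounded and at least $p(|x|)$. For example, $C$ may compute $p(|x|)$ in unary.

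Run both machines on $x$ in lockstep. After $j$ steps, describe them by a *snapshot*: a word of length $|x|+j+1$ whose $i$th letter records the $i$th cell of both tapes and the state of each machine whose head is there. The alphabet $\Delta$ is the disjoint union of these letters, $\Sigma$, and a separator $\diamond$.

The transducer reads blocks terminated by $\diamond$. The first block must be a word $y\in\Sigma^*$. On it, the transducer writes $\diamond\,\iota(y)\,\diamond$, where $\iota(y)$ is the initial snapshot for $y$. Every later block must consist of snapshot letters and show exactly one head of each machine. The transducer guesses whether the block is the last one.

- If it is not, the transducer checks that $C$ has not halted and writes a nondeterministically chosen successor snapshot, followed by $\diamond$.
- If it is, the transducer checks that $C$ has halted and $N$ has accepted. It writes nothing and enters $q_f$ on the final $\diamond$.

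Finite memory suffices, because a step changes only letters at or next to a head and appends one blank letter.

A run ending in $q_f$ reads a word $y\diamond s_0\diamond\dots\diamond s_k\diamond$ and writes $\diamond\,\iota(y)\diamond s_0'\diamond\dots\diamond s_{k-1}'\diamond$, where $s_j'$ is a successor of $s_j$. It is a certificate for $x$ exactly when $y=x$, $s_0=\iota(x)$, and $s_{j+1}=s_j'$ for all $j<k$. In that case $k=t(x)$. This gives (a) and (b), with
$$\tau(x)=|x|+1+\sum_{j=0}^{t(x)}(|x|+j+2).$$
For (c), start from a fresh copy of the initial state. Add a new sink state, with a transition to it from every state, including itself. ∎

### 2.2 A code that cannot be mixed

For integers $B>m\ge1$, let $D_{m,B}$ be the set of vectors $c\in\mathbb N^5$ such that $c_1=1$ and every base-$B$ digit of every coordinate is at most $m$.

**Lemma 2.** *Given $m$, one can compute $B>m$ and linear forms $e_1,\dots,e_6$ on $\mathbb R^5$ with positive integer coefficients such that $e_1,\dots,e_5$ are linearly independent, $e_6=\sum_{i=1}^5 i\,e_i$, and the following hold for all $c,c',c^1,\dots,c^6\in D_{m,B}$ and all indices in $\{1,\dots,6\}$.*

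- *(i) If $e_j(c)=e_{j'}(c')$, then $j=j'$ and $c=c'$.*
- *(ii) If $\sum_{i=1}^5 i\,e_{j_i}(c^i)=e_{j_6}(c^6)$, then $j_i=i$ for all $i$, and $c^1=\dots=c^6$.*

*Proof.* Let $\mathcal M$ be the finite set of integer $5\times5$ matrices with entries of absolute value at most $75m$. Write $\langle E,M\rangle=\sum_{r,s}E_{rs}M_{rs}$. A nonzero polynomial does not vanish at all positive integer points. So we can find a matrix $E$ with positive integer entries and
$$\det E\cdot\prod_{M\in\mathcal M\setminus\{0\}}\langle E,M\rangle\ne0 .$$
Choose $B>m$ with $B>|\langle E,M\rangle|$ for all $M\in\mathcal M$. Let $\beta_1,\dots,\beta_5$ be the standard basis columns and $\beta_6=(1,2,3,4,5)^{\mathsf T}$. Put
$$e_j(c)=\beta_j^{\mathsf T}Ec=\langle E,\beta_jc^{\mathsf T}\rangle .$$

The hypotheses of (i) and (ii) say that $\langle E,M\rangle=0$, where respectively
$$M=\beta_jc^{\mathsf T}-\beta_{j'}(c')^{\mathsf T}\qquad\text{or}\qquad M=\sum_{i=1}^5 i\,\beta_{j_i}(c^i)^{\mathsf T}-\beta_{j_6}(c^6)^{\mathsf T}.$$
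Expanding the vectors from $D_{m,B}$ in base $B$ gives $M=\sum_t B^tM_t$ with all $M_t\in\mathcal M$. If $t$ were least with $M_t\ne0$, then $B$ would divide $\langle E,M_t\rangle$. This contradicts the choice of $E$ and $B$. Hence $M=0$.

In (i), the first column of $M$ gives $\beta_j=\beta_{j'}$. So $j=j'$, and then $c=c'$.

In (ii), the first column gives $\sum_{i\le5} i\,\beta_{j_i}=\beta_{j_6}$. The coordinate sum on the left is at least 15, with equality only if $j_1,\dots,j_5\le5$. On the right it is 1 or 15. Thus $j_6=6$ and $j_1,\dots,j_5\le5$. Since $\beta_6$ has no zero coordinate, $(j_1,\dots,j_5)$ is a permutation. Comparing coordinate $j_i$ now gives $j_i=i$. Finally, row $i$ of $M$ is $i(c^i-c^6)^{\mathsf T}$, so $c^i=c^6$. ∎

### 2.3 The template

Take the transducer of Lemma 1 and a new symbol $\#$. Assign distinct digits in $\{1,\dots,m\}$ to the elements of $Q\sqcup\Delta\sqcup\{\#\}$, and apply Lemma 2. For a word $w$, let $[w]$ be the number it represents in base $B$, with $[\varepsilon]=0$. The map $w\mapsto[w]$ is injective, and $[ww']=B^{|w'|}[w]+[w']$.

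Let $x\in\Sigma^*$, and let $\rho$ be a run with $t\ge0$ transitions that reads $v$, writes $u$ and ends in $q$. The vector
$$c(x,\rho)=(1,\ [q],\ [x\#^t],\ [xu],\ [v])\in D_{m,B}$$
is a *configuration* with *history* $x\#^t$. A configuration determines its history. Let $c^{\rm init}=(1,[q_0],0,0,0)$.

For $\sigma\in\Sigma\cup\{\#\}$ we define finitely many partial affine maps on $\mathbb R^5$, called *$\sigma$-moves*.

- For $\sigma\in\Sigma$ there is one $\sigma$-move. It is defined when $c_2=[q_0]$, by
$$c\mapsto(1,\ [q_0],\ Bc_3+[\sigma],\ Bc_4+[\sigma],\ c_5).$$
- Each transition $(q,a,w,q')$ gives a $\#$-move. It is defined when $c_2=[q]$, by
$$c\mapsto(1,\ [q'],\ Bc_3+[\#],\ B^{|w|}c_4+[w],\ Bc_5+[a]).$$

By Lemma 1(c), only the empty run ends in $q_0$. Therefore, if a $\sigma$-move is defined at a configuration with history $h$, it yields a configuration with history $h\sigma$.

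Write $e(c)=(e_1(c),\dots,e_6(c))$. For a 6-tuple $z$, put
$$\hat z=E^{-1}(z_1,\dots,z_5)^{\mathsf T},\qquad \mathrm{act}(z):\ \bigwedge_{i=1}^6z_i\ne0,\qquad \mathrm{chk}(z):\ z_6=\sum_{i=1}^5 i\,z_i .$$
If $c$ is a configuration, then $z=e(c)$ consists of positive integers, satisfies act and chk, and has $\hat z=c$.

The five relations of $\mathbb A_L$ are the following, where $\sigma$ ranges over $\Sigma\cup\{\#\}$:
$$\begin{aligned}
\mathrm{Init}(z):&\quad z=e(c^{\rm init}),\\
\mathrm{Step}_\sigma(z,z'):&\quad \mathrm{act}(z)\to\Big(\mathrm{chk}(z)\wedge\bigvee_{\sigma\text{-moves }F}\big(\hat z\in\operatorname{dom}F\ \wedge\ z'=e(F(\hat z))\big)\Big),\\
\mathrm{Acc}(z):&\quad \mathrm{act}(z)\to\big(\mathrm{chk}(z)\wedge\hat z_2=[q_f]\wedge\hat z_4=\hat z_5\big).
\end{aligned}$$
After clearing denominators, these are Boolean combinations of integer linear equations. The whole construction is effective.

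### 2.4 Proof of Theorem A

**Reducing $\mathrm{CSP}(\mathbb A_L)$ to $\mathrm{AND}(L)$.** Given an instance, we attach *labels* $(h,j)\in\Sigma^*\#^*\times\{1,\dots,6\}$ to some of its variables. A 6-tuple $y$ of variables *has history $h$* if $y_j$ has label $(h,j)$ for each $j$. To *give $y$ history $h$* is to attach these six labels. If a variable ever receives two different labels, we reject.

First, for every constraint $\mathrm{Init}(y)$, give $y$ history $\varepsilon$. Then, as long as possible, pick an unprocessed constraint $\mathrm{Step}_\sigma(y,y')$ or $\mathrm{Acc}(y)$ in which all six variables of $y$ are labelled, and process it as follows.

1. Reject unless $y$ has some history $h$.
2. For $\mathrm{Step}_\sigma(y,y')$: reject unless $h\sigma\in\Sigma^*\#^*$. Give $y'$ history $h\sigma$.
3. For $\mathrm{Acc}(y)$: write $h=x\#^t$ with $x\in\Sigma^*$. Reject unless $t=\tau(x)$. Append $x$ to the output list.

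On rejection, output a fixed string that encodes no list. Each constraint is processed at most once, so no history is longer than the number of constraints. The procedure therefore runs in polynomial time.

*Suppose the instance has a solution $s$.* We show that the procedure does not reject and that all listed words lie in $L$. We maintain the following invariant.

> Whenever a variable receives a label $(h,j)$, its value under $s$ is $e_j(c)$ for some configuration $c$ with history $h$.

This holds for the labels from Init. By Lemma 2(i), the invariant prevents a variable from receiving two different labels.

Consider a constraint being processed. By the invariant, $s(y)$ satisfies act. Since $s$ is a solution, $s(y)$ also satisfies chk. Lemma 2(ii) now shows that $y$ has a history $h$ and that $s(y)=e(c)$ for a single configuration $c$ with history $h$.

If the constraint is $\mathrm{Step}_\sigma(y,y')$, then $s(y')=e(F(c))$ for a $\sigma$-move $F$. Since $F(c)$ is a configuration with history $h\sigma$, the test in step 2 succeeds and the invariant is preserved.

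If the constraint is $\mathrm{Acc}(y)$, write $c=c(x,\rho)$. The constraint says that $\rho$ is a certificate for $x$. By Lemma 1, $x\in L$ and $h=x\#^{\tau(x)}$.

*Conversely, suppose the procedure does not reject and all listed words lie in $L$.* For each $x\in\Sigma^*$ fix an infinite run $\rho_x$, which begins with a certificate for $x$ if $x\in L$. Lemma 1(c) makes this possible. For $h=x\#^t$, let $c_h$ be the configuration given by $x$ and the first $t$ transitions of $\rho_x$.

Assign $e_j(c_h)$ to every variable labelled $(h,j)$, and $0$ to every unlabelled variable. We check the constraints.

- The Init constraints hold because $c_\varepsilon=c^{\rm init}$.
- A processed Step constraint holds because $c_{h\sigma}$ is obtained from $c_h$ by a $\sigma$-move.
- A processed Acc constraint holds because its word $x$ lies in $L$, so the first $\tau(x)$ transitions of $\rho_x$ form a certificate.
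- In every other constraint, some variable of $y$ has value $0$. Then act fails and the constraint holds.

So the instance has an integer solution. The reduction is thus correct over each of $\mathbb Z$, $\mathbb Q$ and $\mathbb R$.

**Reducing $\mathrm{AND}(L)$ to $\mathrm{CSP}(\mathbb A_L)$.** Given $x$, write $x\#^{\tau(x)}=\sigma_1\cdots\sigma_n$. With $6(n+1)$ distinct variables, form
$$\mathrm{Init}(y^0)\wedge\bigwedge_{i=1}^n\mathrm{Step}_{\sigma_i}(y^{i-1},y^i)\wedge\mathrm{Acc}(y^n).$$
On this instance the procedure above outputs the list $(x)$. Hence the instance is satisfiable exactly when $x\in L$. For a list of words, take the disjoint union of these instances. ∎

**Proof of the Corollary.** (1) If $L$ is a CSP, disjoint union shows that $\mathrm{AND}(L)$ is many-one equivalent to $L$.

(2) If $\mathrm P\neq\mathrm{NP}$, Ladner's theorem [16] gives a language $L\in\mathrm{NP}\setminus\mathrm P$ to which SAT is not polynomial-time Turing reducible. Take $\mathbb A_L$.

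(3) Given a Turing machine $M$, let $L$ consist of those $x\in\mathrm{SAT}$ for which $M$ halts on empty input within $|x|$ steps. We can compute $\mathbb A_L$ from $M$. If $M$ never halts, then $L=\emptyset$ and $\mathrm{CSP}(\mathbb A_L)$ is in P. Otherwise $L$ differs from SAT in finitely many words, and $\mathrm{CSP}(\mathbb A_L)$ is NP-complete. An algorithm separating these cases would solve the halting problem. ∎

## 3. The dichotomy with addition

Restricting relations to lines, intersecting unary relations with their reflections, and propagating Horn clauses are techniques from [4, 5, 7, 14]. Rescaling and Lemma 3 extend arguments of [7], and scaling rational solutions to integer ones appears in [13]. The main new step is Proposition 9, which controls the interaction of order and congruences. We do not use the earlier dichotomies for numeric templates.

Let $G$ be $\mathbb Z$ or $\mathbb Z_{(d)}$. A bar denotes reduction modulo $d$. Call $S\subseteq G^k$ *$d$-tame* if there are finitely many rational affine functions $f_i$ such that membership of $x$ in $S$ depends only on $\bar x$ and on the signs ($-$, $0$ or $+$) of the $f_i(x)$. Call it *conic* if, in addition, the $f_i$ can be chosen linear. We always scale so that $f_i=\ell_i-c_i$, with $\ell_i$ an integer linear form and $c_i\in\mathbb Z$.

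By Presburger's quantifier elimination, the relations of a Presburger template are $d$-tame for a common, computable $d$.

### 3.1 The normal form

Let $\mathbb A$ be a Presburger template containing addition. Put
$$\Lambda(\mathbb A)=\{\lambda\in\mathbb Z:\lambda R\subseteq R\text{ for every relation }R\text{ of }\mathbb A\}.$$
This set contains 1 and is closed under multiplication.

**Lemma 3.** *The set $\Lambda(\mathbb A)$ is pp-definable in $\mathbb A$, and a definition can be computed.*

*Proof.* It is the intersection of the sets $\{\lambda:\lambda a\in R\}$ over all relations $R$ and all $a\in R$. Each of these is pp-definable using addition.

The function $\lambda\mapsto\operatorname{sign}(\lambda\ell_i(a)-c_i)$ on $\mathbb Z$ is the same for all $a$ with $\ell_i(a)>|c_i|$. It is also the same for all $a$ with $\ell_i(a)<-|c_i|$. The function $\lambda\mapsto\overline{\lambda a}$ depends only on $\bar a$. So $R$ splits into finitely many Presburger-definable classes, on each of which the set $\{\lambda:\lambda a\in R\}$ is constant. It suffices to take one $a$ from each nonempty class. ∎

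If $0\in\Lambda(\mathbb A)$, we are in the trivial case of Theorem B. Assume from now on that $0\notin\Lambda(\mathbb A)$.

**Discrete case: $\Lambda(\mathbb A)\subseteq\{1,-1\}$.** Put $G=\mathbb Z$ and $\mathbb A'=\mathbb A$. Let $\mathbb A^*$ be $\mathbb A$ with the relation $\{1\}$ added.

**Dense case: some $\lambda\in\Lambda(\mathbb A)$ has $|\lambda|\ge2$.** Replace $\lambda$ by a power that exceeds all $|c_i|$. Then replace each relation $R$ by $\{a:\lambda a\in R\}$.

The identity is a homomorphism from the old template to the new one, and multiplication by $\lambda$ is a homomorphism back. So the CSP is unchanged. The new template still contains addition, and still $0\notin\Lambda$.

The sign of $\lambda\ell_i(a)-c_i$ is determined by the sign of $\ell_i(a)$. The residue of $\lambda a$ modulo $d$ is determined by that of $a$ modulo $d'=d/\gcd(\lambda,d)$. Thus the new relations are conic and $d'$-tame.

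If the new $\Lambda$ has an element that is not coprime to $d'$, repeat the step with that element. Each repetition lowers the modulus. We end with a template $\mathbb A'$ and a modulus, again called $d$, such that:

- the relations of $\mathbb A'$ are conic and $d$-tame, and hence $1+d\mathbb N\subseteq\Lambda(\mathbb A')$;
- every element of $\Lambda(\mathbb A')$ is nonzero and coprime to $d$.

Put $G=\mathbb Z_{(d)}$. For each relation $R$ of $\mathbb A'$, let
$$R^*=\{a/\nu: a\in R,\ \nu\in1+d\mathbb N\}.$$
Let $\mathbb A^*$ have domain $G$, the relations $R^*$, and the relation $\{1\}$.

Every tuple over $G$ becomes integral after multiplication by some $\nu\in1+d\mathbb N$. This multiplication preserves residues and the signs of linear forms. It follows that $R^*$ is conic and $d$-tame, that its integer tuples are exactly those of $R$, and that $\nu R^*=R^*$ for all such $\nu$. Addition on $\mathbb Z$ becomes addition on $G$.

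**Lemma 4.** *In both cases, $\mathrm{CSP}(\mathbb A)$ and $\mathrm{CSP}(\mathbb A^*)$ are polynomial-time many-one equivalent.*

*Proof.* We have $\mathrm{CSP}(\mathbb A)=\mathrm{CSP}(\mathbb A')$. By scaling, an instance is satisfiable in $\mathbb A'$ exactly when it is satisfiable in $\mathbb A^*$. This gives one reduction.

Every $\lambda\in\Lambda(\mathbb A')$ preserves the relations of $\mathbb A^*$ other than the added $\{1\}$. Some positive power of $\lambda$ equals 1 in the discrete case, and lies in $1+d\mathbb N$ in the dense case. So division by $\lambda$ also preserves these relations.

Given an instance of $\mathrm{CSP}(\mathbb A^*)$, introduce a variable $o$. Replace each constraint $y\in\{1\}$ by $y=o$, and require $o\in\Lambda(\mathbb A')$ using Lemma 3. A solution of the old instance, multiplied by a suitable $\nu\in1+d\mathbb N$, solves the new one in $\mathbb A'$. In the discrete case take $\nu=1$. Conversely, a solution of the new instance, divided by the value of $o$, solves the old one. ∎

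### 3.2 Horn formulas are tractable

**Lemma 5.** *Let $S\subseteq\mathbb Q^k$ be nonempty. Suppose that every line through two points of $S$ contains infinitely many points of $S$. If finitely many affine subspaces cover $S$, then one of them contains $S$.*

*Proof.* Take a minimal subcover $W_1,\dots,W_n$ and suppose $n\ge2$. Choose $a\in S$ lying only in $W_1$ and $b\in S$ lying only in $W_2$. No $W_i$ contains the line through $a$ and $b$. So this line has at most $n$ points in $S$, a contradiction. ∎

**Proposition 6.** *For fixed $G$ and $d$, satisfiability of Horn formulas over $G$ is in P.*

*Proof.* First let $U$ be a conjunction of atoms, with solution set $X\subseteq G^n$. Let $\Pi\subseteq\mathbb R^n$ be the polyhedron defined by its equations and inequalities. By linear programming [20], we can test whether $\Pi$ is empty and otherwise find the inequalities that hold with equality throughout $\Pi$. This gives equations for the affine hull $V$ of $\Pi$.

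Let $K$ be the set of points of $V\cap G^n$ that satisfy the congruences of $U$, so that $X=\Pi\cap K$. Write each congruence as $g=dy$ with a new variable $y$. Then $K\ne\emptyset$ says that a system of integer linear equations is solvable over $G$. We decide this from the Smith normal form, which is computable in polynomial time together with its unimodular transformations [15].

Suppose $a\in K$, and let $V_0$ be the direction space of $V$. Then $K\supseteq a+d(V_0\cap G^n)$. In the discrete case, this set affinely spans $V$, and $\Pi=V$. In the dense case, it is dense in $V$, and hence in the relative interior of $\Pi$. In both cases $X$ is nonempty and has affine hull $V$.

We can therefore decide in polynomial time whether $U$ is satisfiable, and whether it implies a given equation.

Now take a Horn formula and start with $U$ empty. While some unused clause has all its premises implied by $U$, add its conclusion to $U$. Every solution of the formula satisfies $U$, so we reject if $U$ becomes unsatisfiable. Otherwise we accept.

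If we accept, each unused clause has a premise that fails somewhere on $X$. For $a,b\in X$, the point $a+t(b-a)$ lies in $X$ for all $t\in\mathbb Z$ in the discrete case, and for all $t\in G\cap[0,1]$ in the dense case. By Lemma 5, some point of $X$ falsifies all the chosen premises at once. That point satisfies the formula. ∎

### 3.3 Two sources of hardness

From now on, pp-definability refers to $\mathbb A^*$. Using addition and $\{1\}$, we can pp-define every linear equation with coefficients in $G$ and every congruence modulo $d$. Consider two conditions.

**(H1)** No pp-definable set $T\subseteq G$ satisfies $\{0,1\}\subseteq T\subseteq(-\frac13,\frac13)\cup(\frac23,\frac43)$.

**(H2)** For every nonempty pp-definable $S\subseteq G^k$, the set $\bar S$ is a coset of a subgroup of $(\mathbb Z/d\mathbb Z)^k$.

Recall that the cosets are exactly the nonempty sets closed under $(x,y,z)\mapsto x-y+z$.

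**Lemma 7.** *If (H1) or (H2) fails, then $\mathrm{CSP}(\mathbb A^*)$ is NP-hard.*

*Proof.* Let $T$ violate (H1). Reduce from positive 1-in-3-SAT [19] by requiring every variable to lie in $T$ and writing $x+y+z=1$ for each clause. A Boolean solution satisfies these constraints. Conversely, rounding any solution to the nearest integers changes each sum by less than 1, so it gives a Boolean solution.

Let $S$ violate (H2). The preimages in $G$ of the relations of $\mathbb F=(\mathbb Z/d\mathbb Z;+,\{1\},\bar S)$ are pp-definable. So $\mathrm{CSP}(\mathbb F)$ reduces to $\mathrm{CSP}(\mathbb A^*)$. Hardness of $\mathrm{CSP}(\mathbb F)$ goes back to Feder and Vardi [12]. We derive it from the following standard result [11, 17]: if all polymorphisms of a finite template are idempotent, then its CSP is NP-hard unless some polymorphism $f$ of arity $n\ge2$ satisfies
$$f(y,x,\dots,x)=f(x,y,x,\dots,x)=\dots=f(x,\dots,x,y).$$

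Every polymorphism of $\mathbb F$ has the form $\sum a_ix_i$ with $\sum a_i=1$, so it is idempotent. One satisfying these identities must be $a(x_1+\dots+x_n)$ with $na=1$. Choose $r\ge2$ with $n^r\equiv1\pmod d$. Composing $f$ with itself to depth $r$ gives $x_1+\dots+x_{n^r}$. Identifying $n^r-2$ of the variables gives the polymorphism $x-y+z$. Then $\bar S$ would be a coset, which it is not. ∎

### 3.4 The structure of the remaining templates

Assume (H1) and (H2) throughout this subsection.

Call a set *available* if it is pp-definable and $d$-tame. The relations of $\mathbb A^*$, the residue classes, and the sets of $G$-points of rational affine subspaces are available. Available sets are closed under intersections and under preimages by affine maps with coefficients in $G$. We use two instances of this repeatedly.

- If $S$ is available and $a,b\in S$, then $S_{a,b}=\{t\in G:a+t(b-a)\in S\}$ is available and contains 0 and 1.
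- If $T\subseteq G$ is available and $u,u'\in T$, then $T\cap(u+u'-T)$ is available and contains $u$ and $u'$.

**Lemma 8.** *An available subset of $G$ with at least two elements is infinite. Consequently, Lemma 5 applies to every nonempty available set.*

*Proof.* Suppose $T$ is finite, with smallest elements $u<u'$. Then $T'=T\cap(u+u'-T)$ equals $\{u,u'\}$. So $T'_{u,u'}=\{0,1\}$, contrary to (H1). For the second statement, apply the first to the sets $S_{a,b}$. ∎

**Proposition 9.** *Let $S\subseteq G^r$, $r\ge1$, be available and affinely span $\mathbb R^r$. In the dense case, assume that $S$ is conic. Then there is a rational polyhedron $\Pi\supseteq S$ such that*
$$\big(\Pi\cap(S+dG^r)\big)\setminus S$$
*is covered by finitely many rational hyperplanes. In the discrete case $\Pi=\mathbb R^r$. In the dense case the hyperplanes pass through the origin.*

*Proof.* Fix nonconstant functions $f_i=\ell_i-c_i$ witnessing that $S$ is $d$-tame, with all $c_i=0$ in the dense case. A *cell* is a nonempty set of the form
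$$\Gamma=\{x\in\mathbb R^r:\epsilon_if_i(x)>0\text{ for all }i\},\qquad\epsilon_i\in\{1,-1\}.$$
Within a cell, membership in $S$ depends only on the residue. We distinguish two cases.

#### Case I: no available subset of $G$ with at least two elements is bounded.

By Lemma 8, this always holds in the discrete case. Every available $U\subseteq G$ with two distinct elements $u,u'$ is then unbounded in both directions, since otherwise $U\cap(u+u'-U)$ would be bounded.

**Claim 1.** *An available $T\subseteq G$ that contains 0 and 1 contains every $t\in G$ with $|t|$ sufficiently large.*

Let $H$ be the set of residues whose class meets $T$ in an unbounded set. Then $H\ne\emptyset$, and each of these intersections is unbounded in both directions. By tameness there is $K>0$ such that, for $|t|>K$,
$$t\in T\iff\bar t\in H .$$

Take $N\in d\mathbb Z$ with $N>2K$. For every $t$, one of $t$ and $t-N$ has absolute value greater than $K$. So the residues of $T\cap(T+N)$ are exactly $H$. By (H2), $H$ is a coset.

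Let $u\in T$. Choose $u'\in T\setminus\{u\}$ with residue in $H$. The set $T\cap(u+u'-T)$ is unbounded, so $u+u'=t+t'$ for some $t,t'\in T$ with $|t|,|t'|>K$. Hence $u=t-u'+t'$ has residue in $H$. In particular $H$ contains 0 and 1, so $H=\mathbb Z/d\mathbb Z$. This proves Claim 1.

Call $v$ a *direction* of a cell $\Gamma$ if $\epsilon_i\ell_i(v)>0$ for all $i$. Then, for any $x$, we have $x+tv\in\Gamma$ for all large $t$. Call $\Gamma$ *thick* if it has a direction. A thick cell has a direction in $d\mathbb Z^r$.

In the dense case every cell is an open cone, so it is thick. In the discrete case, suppose $\Gamma$ is not thick. By Gordan's theorem [20], there are $\mu_i\ge0$, not all zero, with $\sum\mu_i\epsilon_i\ell_i=0$. Then $\sum\mu_i\epsilon_if_i$ is constant, so some $f_i$ is bounded on $\Gamma$. The integer points of $\Gamma$ therefore lie on finitely many hyperplanes.

In both cases, the points of $G^r$ outside the thick cells are covered by finitely many hyperplanes of the required kind. By Lemma 8, $S$ has a point $a$ in some thick cell $\Gamma_0$. Let $v_0\in d\mathbb Z^r$ be a direction of $\Gamma_0$.

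Let $b\in S$, and let $\Gamma$ be any thick cell, with direction $v\in d\mathbb Z^r$. We find a point of $S\cap\Gamma$ congruent to $b$ in two steps.

1. For a large integer $N$, the point $a'=a+Nv_0$ lies in $S$, and $a'-b$ is a direction of $\Gamma_0$. Apply Claim 1 to $S_{b,a'}$. For large $t\in d\mathbb N$, the point $b'=b+t(a'-b)$ lies in $S\cap\Gamma_0$. It is congruent to $b$.
2. For a large integer $N'$, both $b''=b'+N'v_0$ and $b''+v$ lie in $\Gamma_0$. They are congruent to $b'$, so they lie in $S$. By Claim 1, $b''+tv\in S\cap\Gamma$ for all large integers $t$. These points are congruent to $b$.

Thus $S$ and $S+dG^r$ agree on every thick cell, and we can take $\Pi=\mathbb R^r$.

#### Case II: some available $U\subseteq G$ with at least two elements is bounded.

By Lemma 8, we are in the dense case.

**Claim 2.** *For all reals $\alpha'<\alpha<\beta<\beta'$ there is an available set $I$ with $[\alpha,\beta]\cap G\subseteq I\subseteq(\alpha',\beta')$.*

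Let $s=\sup U$ and $s'=\sup(U\setminus\{s\})$. Suppose $s'<s$. Then $s\in U$, and we can choose $u\in U\setminus\{s\}$ with $u+s>2s'$. This gives $U\cap(u+s-U)=\{u,s\}$, contrary to Lemma 8.

So $s'=s$. By tameness, $U$ contains $C\cap(s-\eta,s)$ for some residue class $C$ and some $\eta>0$. Choose $\delta\in dG$ with $0<\delta(\beta'-\alpha)<\eta$. Then choose $u\in C$ with $u+\delta\beta<s<u+\delta\beta'$.

The available set $\{t\in G:u+\delta t\in U\}$ contains $[\alpha,\beta]\cap G$ and lies below $\beta'$. Applying the same construction to the reflected intervals, and reflecting back, gives an available set that contains $[\alpha,\beta]\cap G$ and lies above $\alpha'$. Their intersection proves Claim 2.

**Claim 3.** *The closure in $\mathbb R$ of an available $T\subseteq G$ is convex.*

Otherwise there are $\alpha<\beta$ in the closure with $T\cap(\alpha,\beta)=\emptyset$. For $u,u'\in T$ sufficiently close to $\alpha,\beta$ respectively, the set $T_{u,u'}$ misses $[\frac13,\frac23]$. Claim 2 gives an available $I$ with $\{0,1\}\subseteq I\subseteq(-\frac13,\frac43)$. Then $T_{u,u'}\cap I$ violates (H1). This proves Claim 3.

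**Claim 4.** *An available $T\subseteq G$ that contains 0 and 1 contains all but finitely many points of $[0,1]\cap G$.*

Choose $0=t_0<\dots<t_n=1$ such that on each interval $J_i=(t_{i-1},t_i)$, membership in $T$ depends only on the residue. Let $H_i$ be the set of residues of $T\cap J_i$. By Claim 3, $H_i\ne\emptyset$, so $T$ is dense in $J_i$. Intersecting $T$ with a set from Claim 2 that lies inside $J_i$ gives an available set whose residues are exactly $H_i$. By (H2), $H_i$ is a coset.

We show that every $u\in T$ at distance less than $t_i-t_{i-1}$ from $J_i$ has residue in $H_i$. Choose $u'\in T\cap J_i$ such that $(u+u')/2\in J_i$. By Claim 3, the set $T\cap(u+u'-T)$ has elements arbitrarily close to this midpoint. So $u+u'=t+t'$ for some $t,t'\in T\cap J_i$. Hence $u=t-u'+t'$ has residue in $H_i$.

Apply this to the points of $T$ near the common endpoint of two adjacent intervals. It gives $H_1=\dots=H_n$. Applied to 0 and 1, it shows that this common coset contains both. The coset is therefore $\mathbb Z/d\mathbb Z$, which proves Claim 4.

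Let $\Pi$ be the closure of $S$ in $\mathbb R^r$. By Claim 4, $\Pi$ contains the segment between any two points of $S$, so it is convex.

Let $a,b\in S$. By Claim 4, $a+t(b-a)\in S$ for arbitrarily small positive $t\in1+dG$. These points are congruent to $b$ and tend to $a$. So $S\cap(b+dG^r)$ is dense in $\Pi$ for every $b\in S$.

Consequently, if $x\in\Pi\cap(S+dG^r)$ lies in a cell, that cell contains a point of $S$ congruent to $x$. Then $x\in S$. All exceptions therefore lie on the hyperplanes $f_i=0$.

It remains to see that $\Pi$ is a rational polyhedron. It is convex with nonempty interior, so the points of $\Pi$ that lie in cells are dense in $\Pi$. A cell that meets $\Pi$ also meets $S$, and then $S$ is dense in that cell. Thus $\Pi$ is a finite union of closures of cells, which are rational polyhedral cones. Being convex, $\Pi$ is the cone generated by all their generators. So it is a rational polyhedral cone. ∎

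**Proposition 10.** *Under (H1) and (H2), every relation of $\mathbb A^*$ is Horn.*

*Proof.* The relation $\{1\}$ is Horn. Let $R\subseteq G^k$ be any other relation. We show by induction on $\dim W$ that $S=R\cap W$ is Horn for every rational affine subspace $W$. In the dense case we consider only linear subspaces $W$.

If $S$ is empty or a single point, equations define it. Otherwise let $V\subseteq W$ be its affine hull, of dimension $r\ge1$. In the dense case, $S$ is conic and closed under multiplication by $1+d$, so $V$ is linear.

Let $V_0$ be the direction space of $V$. The quotient $G^k/(V_0\cap G^k)$ is finitely generated and torsion-free. Since $G$ is a principal ideal domain, $V_0\cap G^k$ is a free direct summand of rank $r$. So there are affine maps $\pi:G^r\to G^k$ and $\pi':G^k\to G^r$, with coefficients in $G$, such that $\pi$ has image $V\cap G^k$ and $\pi'\pi$ is the identity. In the dense case we take them linear.

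Apply Proposition 9 to $\pi^{-1}(S)$. By (H2), the residues of this set form a coset. Every coset in $(\mathbb Z/d\mathbb Z)^r$ is defined by linear congruences modulo $d$, by duality for finite abelian groups.

Substitute $\pi'(x)$ into these congruences and into the inequalities of $\Pi$, and add the equations of $V$. After clearing denominators, we obtain a conjunction of atoms $\theta$ that holds on $S$. Its solutions outside $S$ lie in finitely many proper rational affine subspaces $W_1,\dots,W_n$ of $V$, which are linear in the dense case.

By induction, $R\cap W_i$ has a Horn definition $\varphi_i$. Then $S$ is defined by
$$\theta(x)\wedge\bigwedge_{i=1}^n\big(x\in W_i\to\varphi_i(x)\big).$$
The condition $x\in W_i$ is a conjunction of equations. Adding them to the premises of each clause of $\varphi_i$ turns this into a Horn formula. ∎

### 3.5 Proof of Theorem B

If $0\in\Lambda(\mathbb A)$, an instance is satisfiable exactly when it uses no empty relation. Otherwise, Lemma 4 lets us work with $\mathbb A^*$.

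If all its relations are Horn, the CSP is in P by Proposition 6. If not, Proposition 10 shows that (H1) or (H2) fails. The CSP is then NP-hard by Lemma 7, and hence NP-complete.

For effectiveness, note that $\mathbb A^*$ is computable, by Lemma 3 and the decidability of Presburger arithmetic. Existential sentences over $G$ built from linear inequalities and congruences modulo $d$ are decidable as well. In the discrete case this is again Presburger's theorem. In the dense case, write negated congruences as disjunctions of congruences, pass to disjunctive normal form, and use Proposition 6. This applies because $g>0$ is the Horn formula $g\ge0\wedge(g=0\to1=0)$.

Now search in parallel for Horn definitions of all relations of $\mathbb A^*$ and for a pp-formula that violates (H1) or (H2). Each candidate can be checked by deciding finitely many existential sentences. By Proposition 10, one of the searches succeeds. Output "in P" in the first case and "NP-complete" in the second. ∎

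### 3.6 Examples

1. For $(\mathbb Z;+,\{1\},\le)$ we have $\Lambda=\{1\}$. The order is not Horn in the discrete case, and we recover the NP-completeness of integer programming.
2. Take addition, $x<y$, "$x$ is odd", and $x=y\to u\le v$. Here $\Lambda=1+2\mathbb N$. The normal form is Horn over $\mathbb Z_{(2)}$, so the CSP is in P.
3. Add to the previous example the relation "$x>0$ or $x$ is even". The set $\Lambda$ does not change. An infinite unary Horn relation differs in only finitely many points from the intersection of an interval with a coset. The new relation does not have this form over $\mathbb Z_{(2)}$, so the CSP is NP-complete.

## 4. Scope

Theorem A shows that, unless P = NP, the assumption that the template contains addition cannot be dropped from Theorem B or from the dichotomies of [7] and [14]. The construction uses the constant 1, so it does not decide whether templates definable in $(\mathbb Z;+)$ or $(\mathbb Q;+)$ without constants have a dichotomy. The templates $\mathbb A_L$ are not $\omega$-categorical, so it also leaves open the existence of NP-intermediate $\omega$-categorical CSPs [2].
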